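# A short proof of the two-level principle for the surface operad, with an action of the whole Grothendieck–Teichmüller group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Basualdo Bonatto and Robertson present the modular operad $\mathbf S$ of mapping class groupoids by generators and relations in genus zero and one. They deduce that the Nakamura–Schneps subgroup of $\widehat{GT}$ acts faithfully on its profinite completion. We give short proofs of both theorems, with no complex of markings or of pants decompositions. The argument also shows that all of $\widehat{GT}$ acts.

## 1. Introduction

The main result of [BR] has two parts.

- Theorem 3.18 presents $\mathbf S$ in genus at most one.
- Theorem 4.9 embeds the Nakamura–Schneps monoid in the monoid $\mathrm{End}_0(\widehat{\mathbf S})$ of object-fixing endomorphisms, extending the usual action in genus zero. This gives a faithful Galois action.

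**Earlier proofs.** The presentation goes back to Moore and Seiberg [MS]. The proofs in [FG, BK, HLS] rest on the Cerf theory of Hatcher and Thurston. The proof in [BP] uses instead presentations of all mapping class groups, obtained in [Be] from the curve complex. In [BR], a marking complex with nine families of 2-cells is compared with the complexes of [HLS] and [BK]. Steinebrunner [St] outlines an $\infty$-categorical reduction to low genus based on Harer's theorem on the curve complex.

To obtain the action, [BR] check the genus-one relations by long calculations, the last of which ends by quoting a further calculation from [NS]. For the whole group $\widehat{GT}$, Lochak, Nakamura and Schneps [LNS] construct actions on mapping class groups with at most one marked point. They record the general case as unknown.

**What is new.**

1. The presentation is proved by one induction. A mapping class that respects a cut has a canonical lift to the presented operad. These lifts are consistent because three arcs based on one boundary circle span genus at most one. The two-holed torus needs a one-line braid calculation.
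2. The genus-one relations for the action are obtained by applying Drinfeld's endomorphisms to identities in the braid groups $B_3$ and $B_4$. Only one of the two Nakamura–Schneps relations is used, and no result of [NS] is quoted.
3. That relation follows from the pentagon (§6). Hence all of $\widehat{GT}$ acts on $\widehat{\mathbf S}$.

The list of relations printed in [BR, Theorem 3.18] omits the cyclic symmetry of the generators, and the theorem is false without it (Remark 1). We prove it with these relations restored.

Induction over the curve complex is a known idea [Be, St]. Lemma 2 is a special case of Harer's theorem [Har]. We prove it in full, using his comparison of arcs with curves and Hatcher's surgery [Hat]. The method of §6, which lifts the pentagon to a cyclic cover and forgets strands, follows Enriquez's treatment of distribution relations [E].

## 2. Statements

Morphisms are composed from right to left. A curve and its Dehn twist are denoted by the same letter.

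A modular operad $\mathcal Q$ in groupoids has entries $\mathcal Q(g,n)$ with $n\ge1$ legs, labelled $0,\dots,n-1$ or by any $n$-element set. It has a unit, relabellings, compositions $\circ_i$ and contractions $\xi_{ij}$. Iterating these gives a gluing functor $\mu_K:\prod_v\mathcal Q(g_v,n_v)\to\mathcal Q(g,n)$ for each connected genus-labelled graph $K$ with legs.

### The operad

The objects of $\mathbf S(g,n)$ are the isomorphism classes of connected trivalent ribbon graphs with first Betti number $g$ and $n$ labelled legs. Such graphs have no nontrivial automorphisms. With the unit, they form the free modular operad in sets on a tripod $m$ satisfying $(012)^*m=m$.

Thicken such a graph $G$, and double the result along its boundary except at the ends of the legs. This gives a surface $\Sigma_G$ with a front and a back. Each vertex gives a pair of pants. Each internal edge gives a curve, which we call a *cut* of $G$. The graph, drawn on the front, marks a point on every cut and on every boundary circle $\partial_i$.

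A morphism $G\to G'$ is an isotopy class of orientation-preserving diffeomorphisms $\Sigma_G\to\Sigma_{G'}$ respecting the boundary labels and marked boundary points. Thus $\mathrm{Aut}(G)$ is the mapping class group $\Gamma_{g,n}$. The operations are given by gluing. There are four distinguished morphisms.

- The twist $\tau$ generates $\mathbf S(0,2)=\mathbb Z$, on which $(01)$ acts trivially.
- The braiding $\beta:m\to(12)^*m$ exchanges front and back. It then returns the marked points by twisting through $\frac12,-\frac12,-\frac12$ of a turn at $\partial_0,\partial_1,\partial_2$.
- The associator $\alpha:m\circ_1m\to m\circ_2m$ is the double of the identification of the two thickened trees.
- The switch is $\sigma=c_3c_2c_3\in\mathrm{Aut}(\xi_{12}m)$, where $c_3$ is the cut and $c_2$ is the cycle of the graph.

In type $(1,2)$ put
$$Y=\xi_{12}(m\circ_1m),\qquad O=\xi_{12}(m\circ_2m).$$
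The graph $O$ is a circle with two outward legs. Identify $\Sigma_Y$ with $\Sigma_O$ by $\xi_{12}\alpha$. The cuts of $Y$ are $c_3$ and a separating curve $e$. The cuts of $O$ are $c_3$ and a curve $c_1$. The cycle of either graph is $c_2$.

### The presentation

Let $\mathbf m,\mathbf t,\mathbf b,\mathbf a,\mathbf s$ be an object and morphisms in $\mathcal Q$ with the same shapes as $m,\tau,\beta,\alpha,\sigma$. Write $\mathbf t_0=\mathbf t\circ_1\mathrm{id}$ and $\mathbf t_i=\mathrm{id}\circ_i\mathbf t$, and put $\mathbf d=\xi_{12}\mathbf t_1$. Define the following automorphisms of the object corresponding to $O$.

- For $i=1,3$, let $\mathbf d_i$ be $\mathbf t$ inserted on the edge $c_i$.
- Let $\mathbf s'=\xi_{12}(\mathbf a)\,(\mathrm{id}\circ_1\mathbf s)\,\xi_{12}(\mathbf a)^{-1}$.
- Apply $\mathbf b$ at both vertices, with the leg in position $0$. This returns $O$ with its two edges exchanged. Let $\mathbf h$ be this morphism multiplied by $\mathbf d_1\mathbf d_3$.

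In $\mathbf S$, the last morphism is the rotation of $\Sigma_O$ through $\pi$ about the axis through its legs, completed by positive half twists at both boundary circles. We call it $h$.

**Theorem A.** *Maps of modular operads $\mathbf S\to\mathcal Q$ correspond bijectively to tuples $(\mathbf m,\mathbf t,\mathbf b,\mathbf a,\mathbf s)$ satisfying the following relations.*

- **(S)** $(012)^*\mathbf m=\mathbf m$.
- **(Bal)** *The pentagon, the two hexagons, and* $\mathbf t_0=\mathbf t_1\mathbf t_2\cdot(12)^*\mathbf b\cdot\mathbf b$.
- **(Cyc)** $(01)^*\mathbf t=\mathbf t$, $\quad(01)^*\mathbf b=\mathbf t_2^{-1}\mathbf b^{-1}$, $\quad(0123)^*\mathbf a=\mathbf a^{-1}$.
- **(G1a)** $\mathbf s^2=\xi_{02}(\mathbf b^{-1})$.
- **(G1b)** $\mathbf d^{-1}\mathbf s\,\mathbf d^{-1}\mathbf s\,\mathbf d^{-1}=\mathbf s$.
- **(G2)** $\mathbf h=\mathbf s'\,\mathbf d_3^{-1}\mathbf d_1\,\mathbf s'$.

*In particular, every map between the genus-one truncations extends uniquely to a map $\mathbf S\to\mathcal Q$.*

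Here (Bal) consists of the axioms of a balanced monoidal category, which are (P), (H1), (H2) and (T) in [BR]. The left side of (G2) is written in [BR] as another word, which they identify with the simultaneous half twist $h$. By Lemma 3 below, all ways of gluing $h$ from morphisms of the two pairs of pants give the same relation.

**Remark 1.** The relations (Cyc) appear as $(\star)$ in [BR], but not in their Theorem 3.18. They cannot be left out. Let $\mathcal Q(0,n)$ be the first homology group of the $n$-holed sphere, viewed as a one-object groupoid, with gluing induced by inclusion. Let $\mathcal Q$ be trivial in positive genus. Take $\mathbf t=[\partial_0]$ and $\mathbf a=\mathbf b=0$. The last relation of (Bal) reads $[\partial_0]=-[\partial_1]-[\partial_2]$, and all other relations except (Cyc) hold trivially. But $(01)^*\mathbf t=-\mathbf t\ne\mathbf t$, so this tuple comes from no map $\mathbf S\to\mathcal Q$.

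### The action

We use Drinfeld's conventions [D, §4]. The monoid $\underline{GT}$ consists of the pairs $F=(\lambda,f)$, with $\lambda=2\nu+1$, $\nu\in\widehat{\mathbb Z}$ and $f\in\widehat F_2$, such that
$$f(x,y)f(y,x)=1,\tag{I}$$
$$f(z,x)z^\nu f(y,z)y^\nu f(x,y)x^\nu=1\quad\text{when } xyz=1,\tag{II}$$
$$f(x_{01},x_{12}x_{13})f(x_{02}x_{12},x_{23})=f(x_{12},x_{23})f(x_{01}x_{02},x_{13}x_{23})f(x_{01},x_{12}).\tag{III}$$
The last equation is in the profinite pure braid group on strands $0,1,2,3$.

These equations say that replacing the braiding by $\beta\,x_{12}^\nu$ and the associator by $\alpha\,f(x_{12},x_{23})$ defines an endomorphism of profinite parenthesized braids. The monoid law is composition of these endomorphisms, and $\widehat{GT}$ is the group of units.

Abelianizing (III) shows that $f$ lies in the closed commutator subgroup. Hence a factor that commutes with both arguments of $f$ can be dropped from either of them.

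Let $\widehat{\mathbf S}$ be the entrywise profinite completion of $\mathbf S$. Each entry has finitely many objects, and completion preserves finite products. So $\widehat{\mathbf S}$ is a modular operad, and every map $\mathbf S\to\widehat{\mathbf S}$ extends uniquely to a continuous endomorphism.

**Theorem B.** *There is an injective homomorphism of monoids $\underline{GT}\to\mathrm{End}_0(\widehat{\mathbf S})$ that is the standard action in genus zero:*
$$\mathbf t=\tau^\lambda,\qquad \mathbf b=\beta\,(\tau_0\tau_1^{-1}\tau_2^{-1})^\nu,\qquad \mathbf a=\alpha\,f(c,c').\tag{1}$$
*Here $c$ and $c'$ are the cuts of the source and target of $\alpha$.*

Restricting to the Nakamura–Schneps submonoid gives [BR, Theorem 4.9]. Restricting along $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)\hookrightarrow\widehat{GT}$ [Ih] gives the faithful Galois action. Each boundary twist is raised to the power $\lambda$, so $\widehat{GT}$ also acts on the profinite pure mapping class groups with any number $n\geq1$ of marked points. This is the case left open in [LNS].

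### Classical facts used

Besides elementary surface topology, we use the following.

**(F1) Coherence** [Fr, Theorem 6.2.4; BHR, §7]. Mapping class groups of holed discs are pure ribbon braid groups. This identifies the genus-zero part of $\mathbf S$, rooted at leg $0$, with the operad of parenthesized ribbon braids. As an ordinary operad, it is generated by $m,\tau,\beta,\alpha$ subject to (Bal).

**(F2) Cutting** [FM, §3.6]. Cut a surface along disjoint, pairwise non-isotopic, essential non-peripheral curves. Gluing defines a homomorphism from the product of the mapping class groups of the pieces. Its kernel is generated by the elements $c_+c_-^{-1}$, where $c_\pm$ are the two copies of a cutting curve.

**(F3) Two tori** [FM, §§3.6, 4.4, 9.4]. We have $\Gamma_{1,1}=B_3$ with Artin generators $c_2,c_3$, and $\sigma^4$ is the boundary twist. We have $\Gamma_{1,2}=B_4\times\langle\partial_0\rangle$ with Artin generators $c_1,c_2,c_3$. The half twist of $B_4$,
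$$\Delta=c_3c_2c_1\sigma=\sigma c_3^{-1}c_1\sigma,\tag{2}$$
satisfies $\Delta^2=\partial_0\partial_1$. Both groups are torsion-free.

**(F4) Quillen's lemma** [Q, Corollary 1.8]. Let $Z\subset X\times X'$ be a downward closed subset of a product of posets. If all fibres of both projections are contractible, then $X\simeq X'$.

## 3. Three arcs span genus at most one

Let $\Sigma$ have genus $g$ and $n\geq1$ boundary circles. From now on, *curves* are essential and non-peripheral, and are taken up to isotopy. The simplices of the curve complex $\mathcal C$ are the *multicurves*, that is, the nonempty sets of pairwise disjoint curves.

**Lemma 2.** *If $g\ge2$, or if $g=1$ and $n\ge3$, then $\mathcal C$ is connected and simply connected.*

*Proof.* An *arc* is an isotopy class of embedded arcs that have both ends on $\partial_0$ and are not homotopic into $\partial_0$. Let $\mathcal A$ be the complex of systems of disjoint arcs. Geodesic representatives realize all disjointness among arcs and curves simultaneously.

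*Step 1. Let $M$ be a multicurve or the empty set. The subcomplex $\mathcal A_M$ of arcs disjoint from $M$ is contractible.*

The piece of $\Sigma\setminus M$ containing $\partial_0$ has negative Euler characteristic, so it contains an arc $\eta$. Fix an endpoint $p$ of $\eta$. Take a simplicial map from a sphere to $\mathcal A_M$. Represent the images of its vertices by arcs in general position that miss $M$, with adjacent vertices represented by disjoint arcs.

Suppose some of these arcs meet $\eta$. Let $x$ be the intersection point nearest to $p$, and let $\gamma$ be the arc through $x$. Continue each half of $\gamma$ from $x$ along $\eta$ towards $p$, and push it off. At least one of the two resulting arcs is essential, since $\gamma$ is homotopic to their concatenation.

That arc misses $M$, $\gamma$, and every chosen arc that missed $\gamma$. Substituting it for $\gamma$ therefore changes the map by a homotopy. It also lowers the total number of intersections with $\eta$. After finitely many steps, the map lands in the star of $\eta$.

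*Step 2. The subcomplex $\mathcal A'$ of systems that miss some curve is homotopy equivalent to $\mathcal C$.*

For a system $R$, let $N$ be a regular neighbourhood of $\partial_0\cup R$. If no boundary circle of $N$ is a curve, then $\Sigma$ is $N$ with discs and boundary collars attached. In that case $R\notin\mathcal A'$, and we say that $R$ *fills*. Otherwise, a boundary curve of $N$ is a cone point for the complex of curves that miss $R$. Now apply Step 1 and (F4) to the set of disjoint pairs $(R,M)$.

*Step 3. Counting.*

If $k$ arcs fill, then $N$ has genus $g$, Euler characteristic $-k$, and at least $\max(n,2)$ boundary circles. Hence
$$k\ge 2g-2+\max(n,2).$$
Unless $(g,n)=(1,3)$, this gives $k\ge4$. Then $\mathcal A'$ contains the 2-skeleton of the contractible complex $\mathcal A$, and we are done.

*Step 4. The case $(1,3)$.*

Here $\mathcal A'$ contains the 1-skeleton of $\mathcal A$. We must contract the boundary of each filling triangle $R$ inside $\mathcal A'$. By the count in Step 3, $R$ has exactly two complementary regions, one containing $\partial_1$ and the other $\partial_2$.

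In the first region choose a separating arc $\delta$ that encircles only $\partial_1$. If $\delta\notin R$, it suffices to treat the other three faces of the tetrahedron $R\cup\{\delta\}$. So we may assume that $R=\{\gamma,\gamma',\delta\}$.

The region outside $\delta$ contains $\partial_2$. Band $\delta$ to $\partial_2$ within that region. This gives a separating arc $\epsilon$, disjoint from $R$, that encircles $\partial_1$ and $\partial_2$.

The triple $\{\gamma,\gamma',\epsilon\}$ misses a curve around these two holes. The triples $\{\gamma,\delta,\epsilon\}$ and $\{\gamma',\delta,\epsilon\}$ have at least three complementary regions, so they do not fill. Thus the other three faces of $R\cup\{\epsilon\}$ lie in $\mathcal A'$. ∎

## 4. Proof of Theorem A

### The relations hold in $\mathbf S$

Relation (Bal) is part of (F1). Relations (S) and (Cyc) are immediate from the descriptions of the generators. Relation (G1b) is the braid relation between $c_2$ and $c_3$.

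For (G1a) and (G2), note that two elements of a torsion-free group are equal if they induce the same conjugation and have the same square. The rotation $\xi_{02}(\beta^{-1})$ preserves $c_2$ and $c_3$, and its square is the boundary twist. So it equals $\sigma^2$. The rotation $h$ preserves $c_2$, exchanges $c_1$ and $c_3$, and has square $\partial_0\partial_1$. So $h=\Delta$, and (G2) is the identity (2).

Let $\mathcal P$ be the modular operad with the same objects as $\mathbf S$, presented by $\mathbf t,\mathbf b,\mathbf a,\mathbf s$ and the stated relations. It exists because, once the objects are fixed, all the axioms are equations. We must show that the resulting map $\pi:\mathcal P\to\mathbf S$ is an isomorphism.

Gluing is functorial. So every morphism of $\mathcal P$ is a composite of *elementary* morphisms, each obtained by gluing one relabelled generator, or its inverse, to identities.

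### Genus zero

By (F1), in genus zero $\pi$ has a section $j$ that is a map of ordinary operads. It is onto provided that every relabelled generator lies in its image.

For $\mathbf t$ and $\mathbf a$ this follows from (Cyc), since any relabelling is a rotation followed by a permutation of the inputs. For $\mathbf b$, consider the subgroupoid of $\mathcal P(0,3)$ generated by $\mathbf b$ and the twists on the legs. It lies in the image of $j$. It is stable under $(01)$ by (Cyc) and under $(12)$ by (Bal), hence under all relabellings.

### Type $(1,1)$

The group $\mathcal P(1,1)$ is generated by $\mathbf s$, $\mathbf d$, $\xi_{02}\mathbf b$ and the twist on the leg. The genus-zero case gives
$$(\xi_{02}\mathbf b)^2=\xi_{02}\big((02)^*\mathbf b\cdot\mathbf b\big)=\xi_{02}(\mathbf t_1^{-1}),$$
which is the inverse of that twist. So by (G1a), the elements $\mathbf s$ and $\mathbf d$ generate.

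Relation (G1b) is the braid relation between $\mathbf d$ and $\mathbf d^{-1}\mathbf s\mathbf d^{-1}$. We obtain a surjection $B_3\to\mathcal P(1,1)$ whose composite with $\pi$ is the isomorphism of (F3). Hence $\pi$ is bijective in type $(1,1)$.

### Canonical lifts

Now let $g\ge1$ and $(g,n)\ne(1,1)$. By induction on the number $3g-3+n$ of cuts, assume that $\pi$ is bijective in all types with fewer cuts. Call $\phi:G\to G'$ in $\mathbf S(g,n)$ *reducible* if it takes some cut of $G$ to a cut of $G'$.

**Lemma 3.** *Every reducible $\phi$ has a canonical lift $\tilde\phi$ to $\mathcal P$, with the following properties.*

1. *A morphism of $\mathcal P$ obtained by gluing along a nonempty set of cuts is the canonical lift of its image. In particular, canonical lifts generate $\mathcal P(g,n)$.*
2. *If $c$, $\phi(c)$ and $\psi\phi(c)$ are all cuts for some $c$, then $\widetilde{\psi\phi}=\tilde\psi\tilde\phi$.*

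*Proof.* Choose a nonempty set $M$ of cuts that $\phi$ takes to cuts, and let $K$ be its dual graph. Then $\phi$ identifies $K$ with the dual graph of $\phi(M)$. This identification depends only on the isotopy class of $\phi$, since no curve is isotopic to its reverse.

Isotope $\phi$ to respect these cuts and their marked points. Then $\phi=\mu_K(\phi_v)$, and each piece has fewer cuts. Put
$$\tilde\phi=\mu_K(\pi^{-1}\phi_v).$$

By (F2), the $\phi_v$ are unique up to moving twists from one side of a cut to the other. Such a move does not change $\tilde\phi$, because gluing is associative and $(01)^*\mathbf t=\mathbf t$.

Enlarging $M$ does not change $\tilde\phi$ either, because $\pi^{-1}$ commutes with gluing inside the pieces. Comparing with the largest possible $M$ shows that $\tilde\phi$ is independent of $M$.

The first assertion of (1) now holds by construction. In an elementary morphism, the generator lies in a piece of type $(0,3)$, $(0,4)$ or $(1,1)$, once a twist is absorbed into an adjacent tripod. That piece is not the whole surface, so every elementary morphism is a canonical lift. For (2), cut along $c$ and use the functoriality of $\mu_K$. ∎

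### Type $(1,2)$

Every object is isomorphic to $O$ or $Y$ by a morphism taking all cuts to cuts. By Lemma 3, $\mathcal P(1,2)$ is therefore connected, and its full subgroupoid on $O$ and $Y$ is generated by lifts of reducible morphisms among these two objects. Identify $Y$ with $O$ by $\xi_{12}\mathbf a$. These lifts then generate the group $\tilde\Gamma=\mathrm{Aut}_{\mathcal P}(O)$.

By Lemma 3(2), lifting is a homomorphism on each of three subgroups of $\Gamma_{1,2}$:

- $\mathrm{Stab}(e)$, lifted at $Y$;
- $\mathrm{Stab}\{c_1,c_3\}$, lifted at $O$;
- $\mathrm{Stab}(c_3)$, where the choice of source and target is irrelevant because $\xi_{12}\alpha$ preserves $c_3$.

In particular, the third homomorphism agrees with each of the others where both are defined.

A reducible morphism either preserves the cut $e$ of $Y$, or preserves $c_3$ after composing with $h$ at one or both ends if necessary. So $\tilde\Gamma$ is generated by $\tilde h$ and the lifts of $\mathrm{Stab}(e)$ and $\mathrm{Stab}(c_3)$.

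We have $\mathrm{Stab}(e)=\langle c_2,c_3,\partial_0,\partial_1\rangle$. The group $\mathrm{Stab}(c_3)$ is generated by $c_1$ together with elements that also fix $e$. Indeed, $\sigma^2$ exchanges the sides of $c_3$, and the group of the four-holed sphere obtained by cutting along $c_3$ is generated by $c_1$, $e$ and boundary twists.

Thus $\tilde\Gamma$ is generated by the lifts of $h,c_1,c_2,c_3,\partial_0,\partial_1$. We drop the tildes. The three homomorphisms show that the $\partial_i$ are central in $\tilde\Gamma$ and that
$$c_1c_3=c_3c_1,\qquad c_2c_3c_2=c_3c_2c_3=\sigma,\qquad c_1h=hc_3,\qquad h^2=\partial_0\partial_1 .$$
Relation (G2) says that $h=c_3c_2c_1\sigma$. Therefore
$$c_3\,(c_1c_2c_1)\,\sigma=c_1h=hc_3=c_3\,(c_2c_1c_2)\,\sigma,$$
which gives the remaining braid relation.

The generators $h$ and $\partial_1$ are redundant, so we obtain a surjection $B_4\times\mathbb Z\to\tilde\Gamma$. Its composite with $\pi$ is the isomorphism of (F3). Hence $\pi$ is bijective in type $(1,2)$.

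### All other types

Fix an object $G_0$. Call $\phi:G_0\to G$ *adapted* to a multicurve $M$ on $\Sigma_{G_0}$ if it takes every curve of $M$ to a cut. Adapted morphisms exist, because $M$ extends to a pants decomposition.

Let $E_M$ be the set of functions $L$ that assign a lift $L(\phi)\in\pi^{-1}(\phi)$ to every adapted $\phi$, subject to
$$L(\psi)=\widetilde{\psi\phi^{-1}}\;L(\phi).$$
By Lemma 3(2), the value of $L$ at any one adapted morphism can be chosen freely, and it determines $L$. Hence for $M\subset M'$ the restriction $E_M\to E_{M'}$ is a bijection. So $E$ is a local system of sets on the curve complex, and by Lemma 2 it is constant.

Take the global section with $L(\mathrm{id})=\mathrm{id}$. It assigns a single lift $L(\phi)$ to every $\phi$ with source $G_0$, because the curves to which $\phi$ is adapted span a simplex. It satisfies $L(\chi\phi)=\tilde\chi L(\phi)$ for every reducible $\chi$.

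By Lemma 3(1), it follows that $L(\pi u)=u$ for every morphism $u$ of $\mathcal P$ with source $G_0$. So $L$ is inverse to $\pi$. This completes the induction and proves Theorem A. ∎

## 5. Proof of Theorem B

Fix $F=(\lambda,f)\in\underline{GT}$. Let $W=\langle u,w\mid (uw)^2=(wu)^2\rangle$.

**Lemma 4.** *There is $r\in\widehat{\mathbb Z}$ such that, in $\widehat W$,*
$$f(u,w^2)=w^{2r}f(u^2,w)\,u^{2r}(uw)^{-2r}.$$

The group $W$ is the index-three subgroup $\langle\beta_1,\beta_2^2\rangle$ of $B_3=\langle\beta_1,\beta_2\rangle$. For $F$ in the Nakamura–Schneps monoid, Lemma 4 is therefore the defining relation (NS II) of [BR], with $r=2\rho_2$. So this section alone proves [BR, Theorem 4.9]. The general case of the lemma is proved in §6.

### Drinfeld's endomorphisms

For each parenthesization of $k$ strands, $F$ induces an endomorphism of $\widehat B_k$. Let $\Phi$ be the one for $\bullet(\bullet\bullet)$ on $B_3=\langle c_2,c_3\rangle$. Let $\Psi$ be the one for $(\bullet\bullet)(\bullet\bullet)$ on $B_4=\langle c_1,c_2,c_3\rangle$. Put $w=\sigma^2$, which is central in $B_3$. Then
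$$\Phi(c_3)=c_3^\lambda,\quad \Phi(w)=w^\lambda,\quad \Psi(c_1)=c_1^\lambda,\quad\Psi(c_3)=c_3^\lambda,\quad\Psi(\Delta)=\Delta^\lambda.\tag{3}$$

Indeed, $F$ raises to the power $\lambda$ the double braiding of two blocks that are bracketed together, and also their braiding if the blocks have the same shape. The braid $w$ is $c_3^2$ times such a double braiding. The braid $\Delta$ is $c_1c_3$ times the braiding of the two pairs. In both cases the two factors commute.

A single associator leads from $(\bullet\bullet)(\bullet\bullet)$ to $\bullet(\bullet(\bullet\bullet))$. It contributes $f(c_1^2,wc_3^{-2})=f(c_1^2,w)$. Hence
$$\Psi(\sigma)=f(c_1^2,w)^{-1}\,\Phi(\sigma)\,f(c_1^2,w).\tag{4}$$

### The relations

Put $\mathbf m=m$, define $\mathbf t,\mathbf b,\mathbf a$ by (1), and set
$$\mathbf s=c_3^{-4r}\,\Phi(\sigma)\,c_3^{4r}.$$

*Genus zero.* The pentagon and hexagons hold by the definition of $\underline{GT}$. The relations involving only $\mathbf b$ and $\mathbf t$ hold because (1) multiplies all twists and half twists by $\lambda$. The rotation $(0123)$ exchanges $c$ and $c'$, so the last relation of (Cyc) is (I).

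*Relations (G1a) and (G1b).* We have
$$\xi_{02}(\mathbf b^{-1})=\sigma^2\sigma^{4\nu}=w^\lambda=\mathbf s^2.$$
Relation (G1b) is the image of the same relation in $B_3$ under the homomorphism $c_3^{-4r}\Phi(-)c_3^{4r}$.

*Relation (G2).* Its left side is $\mathbf h=h(\partial_0\partial_1)^\nu=\Delta^\lambda$. Since $e=w^2$, relation (I) gives
$$\mathbf s'=f(c_1,w^2)^{-1}\,\mathbf s\,f(c_1,w^2).$$

The element $c_3$ commutes with $c_1$ and $w$, and $\Delta^2$ is central. Squaring (2) therefore gives $(c_1w)^2=\Delta^2c_3^2=(wc_1)^2$. So Lemma 4 applies with $u=c_1$, and yields
$$c_3^{4r}f(c_1,w^2)=w^{2r}f(c_1^2,w)\,(c_1c_3)^{2r}\Delta^{-2r}.$$
As $w$ commutes with $\Phi(\sigma)$, equation (4) shows that
$$\mathbf s'=\Psi'(\sigma),\qquad\text{where }\ \Psi'=(c_1c_3)^{-2r}\,\Psi(-)\,(c_1c_3)^{2r}.$$

The element $c_1c_3$ commutes with $c_1$, $c_3$ and $\Delta$. By (3), $\Psi'$ sends these three elements to $\mathbf d_1$, $\mathbf d_3$ and $\mathbf h$. So (G2) is the image of the identity (2) under $\Psi'$.

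Theorem A now gives an object-fixing endomorphism $\iota_F$ of $\widehat{\mathbf S}$.

### Multiplicativity and injectivity

The endomorphism $\iota_F$ has two properties. It is given by (1) in genus zero. On $\widehat\Gamma_{1,1}$ it is $\Phi$ followed by conjugation by a power of $c_3$.

These properties determine it. Changing the exponent by $k$ conjugates the right side of (G2) by $c_3^k$ and leaves the left side unchanged. So $c_3^k$ must commute with $\Delta^\lambda$, which means that $c_1^k=c_3^k$ in $\widehat B_4$. The underlying permutations show that $k$ is even, and linking numbers then give $k=0$.

By (3), the two properties are preserved under composition. Hence $F\mapsto\iota_F$ is a homomorphism of monoids.

It is injective because $\mathbf t$ determines $\lambda$ and $\mathbf a$ determines $f$. For the latter, $\langle c,c'\rangle$ is free of rank two and is a direct factor of $\Gamma_{0,4}$. ∎

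## 6. Proof of Lemma 4

View $PB_4$ as the pure mapping class group of a disc with marked points $0,1,2,3$ on the real axis. Let $T_J$ be the twist about the round circle enclosing a set $J$ of consecutive points. After inserting commuting factors, (III) becomes
$$f(T_{01},T_{123})\,f(T_{012},T_{23})=f(T_{12},T_{23})\,f(T_{012},T_{123})\,f(T_{01},T_{12}).\tag{5}$$

Take the double cover of the disc branched at $0$, and label the preimages of the other points $\pm1,\pm2,\pm3$. Every pure braid has a unique lift fixing the boundary. Let $H\subset PB_4$ be the subgroup whose lifts fix all six points. It is the kernel of a homomorphism to $(\mathbb Z/2)^3$.

Cap the cover with a disc, and forget all marked points except $-3,1,2,3$. This defines a homomorphism
$$\theta:H\to\langle x,y\rangle$$
to the pure mapping class group of the four-punctured sphere. That group is free on the twists $x$ about $\{1,2\}$ and $y$ about $\{2,3\}$. Since $H$ has finite index, $\theta$ extends continuously to the closure of $H$ in $\widehat{PB}_4$.

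Each factor $f(g_1,g_2)$ of (5) lies in the closure of $H\cap\langle g_1,g_2\rangle$, because $f$ is a limit of products of commutators. We apply $\theta$ to four of the factors.

- The twists $T_{12}$ and $T_{23}$ lie in $H$ and map to $x$ and $y$. Their factor maps to $f(x,y)$.
- The twists $T_{01}$ and $T_{123}$ preserve the circle around $\{2,3\}$. So $\theta(H\cap\langle T_{01},T_{123}\rangle)$ centralizes $y$, and hence lies in $\langle y\rangle$. Their factor maps to a profinite power of $y$.
- The twists $T_{012}$ and $T_{123}$ preserve the circle around $\{1,2\}$. Their factor maps likewise to a power of $x$.
- The twists $T_{01}$ and $T_{12}$ preserve the circle around $\{0,1,2\}$, whose preimage becomes the curve $x$. Their factor also maps to a power of $x$.

Thus (5) gives, for some $p,q\in\widehat{\mathbb Z}$,
$$\theta\big(f(T_{012},T_{23})\big)=y^p f(x,y)\,x^q.\tag{6}$$

In the free group on $u,w$, let $U$ be the index-two subgroup of words of even degree in $u$. It is generated by $u^2$, $w$ and $(uw)^2$, and its closure contains $f(u,w)$. Substituting $u=T_{012}$ and $w=T_{23}$ maps $U$ into $H$. We claim that
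$$\theta(u^2)=x,\qquad\theta(w)=y,\qquad\theta\big((uw)^2\big)=1.\tag{7}$$

The square of the twist about a circle enclosing $0$ lifts to the twist about its connected preimage. This gives the first equation, and the second was noted above.

For the third, the lantern relation gives $uw=T_{01}T_{0123}T'^{-1}$. Here $T'$ is the twist about a circle enclosing $0,1,3$, and the three factors commute. So $(uw)^2$ lifts to a product of twists and inverse twists about circles enclosing one, four and three of the retained points. All of these are trivial on the four-punctured sphere. This proves (7).

Let $\overline W=\langle u,w\mid(uw)^2=1\rangle$, and map $\langle x,y\rangle$ to $\overline W$ by $x\mapsto u^2$, $y\mapsto w$. By (7), the composite of this map with $\theta$ is the natural map $U\to\overline W$. So in the completion of $\overline W$, equation (6) gives
$$f(u,w)=w^p f(u^2,w)\,u^{2q}.$$

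Exchanging $u$ and $w$ is an automorphism of $\overline W$. Applying it and using (I) gives
$$f(u,w)=w^{-2q}f(u,w^2)\,u^{-p}.$$
Hence $f(u,w^2)=w^kf(u^2,w)u^k$, where $k=p+2q$.

Finally, $\overline W$ is the quotient of $W$ by the central element $(uw)^2$. So in $\widehat W$ we have
$$f(u,w^2)=w^kf(u^2,w)\,u^k(uw)^{-2r}$$
for some $r\in\widehat{\mathbb Z}$. Passing to the abelianization $\widehat{\mathbb Z}^2$ gives $k=2r$. ∎
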